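\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[capitalize,noabbrev]{cleveref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainthm}{Theorem}
\newtheorem{mainprob}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\XX}{\mathbb X}
\newcommand{\Rich}{\mathcal R}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Ycal}{\mathcal Y}
\newcommand{\calpha}{\check\alpha}
\newcommand{\cbeta}{\check\beta}
\newcommand{\ceta}{\check\eta}
\newcommand{\Zo}{\mathring Z}
\newcommand{\CT}{\operatorname{CT}}
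\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\inv}{^{-1}}

\begin{document}

\title[Mirror symmetry for singular Schubert varieties]{Mirror symmetry for singular Schubert and Richardson varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a mirror theorem for every Schubert variety, and more generally every projected Richardson variety, in a flag variety $G/P$ of arbitrary Lie type. No smoothness or Fano hypothesis is made. We count the rational curves in the smooth locus that pass through a general point and cross the anticanonical boundary at prescribed parameters. Each such count is the constant term of a monomial in generalised minors on an open Richardson variety of the Langlands dual group. For terminal Gorenstein Fano varieties in this class, which include all simply-laced Gorenstein Fano Schubert varieties, the sum of these minors is a superpotential whose period is the quantum period of every smoothing and every small resolution. The proof identifies both sides with the contravariant form on the Verma module of highest weight $-\check\rho$.
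\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a simply-connected simple algebraic group $G$ over $\CC$, opposite Borel subgroups $B,B_-$, and a parabolic subgroup $P\supseteq B$. For Weyl group elements $v\le w$ with $w\in W^P$, the \emph{projected Richardson variety}
\[
X=\XX^v_{w,P}\subseteq G/P
\]
is the closure of the image of $\Rich^v_w:=BwB/B\cap B_-vB/B$. For $v=e$ this is the Schubert variety $\XX_{w,P}$, for $P=B$ it is a Richardson variety, and in a Grassmannian it is a positroid variety. The variety $X$ is normal, and the complement of its open stratum $\Rich^v_w$ is an anticanonical divisor $\partial X$ \cite{KLS}. Li, Rietsch and Yang \cite{LRY25} used this divisor to give criteria for a Schubert variety to be factorial, Gorenstein or Fano.

Mirror symmetry predicts that the rational curves on such a pair are encoded by a superpotential with one summand for each component of $\partial X$. For $X=G/P$ the superpotential was constructed by Rietsch \cite{Rie}, and the prediction is a theorem \cite{MR,LT,Chow}. Superpotentials for Schubert varieties were introduced by Rietsch and Williams \cite{RW} in Grassmannians and by Li, Rietsch and Yang \cite{LRY26} in general. Most Schubert varieties are singular, however, and have no Gromov--Witten theory in the usual sense. For this reason the mirror theorem of \cite{RW} concerns polytopes rather than curves. The paper \cite{LRY26} treats several families of smooth Fano Schubert varieties and leaves the formulation in the singular case open. Johnston \cite{Joh} also suggests that quantum periods should make sense for Schubert varieties. This leads to the following problem.

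\begin{mainprob}\label{problem}
Formulate and prove a curve-counting mirror theorem for arbitrary, possibly singular, Schubert varieties.
\end{mainprob}

We solve Problem~\ref{problem} at the level of periods, for all projected Richardson varieties and uniformly in the Lie type.

\subsection{}
Let $\mathcal D$ be the set of irreducible components of $\partial X$. Given $d=(d_D)\in\NN^{\mathcal D}$, choose pairwise distinct points $p_{D,j}\in\Aff^1$ for $1\le j\le d_D$, and then a general point $o\in X$. Let $N_X(d)$ be the number of morphisms
\begin{equation}\label{e:count}
f:\PP^1\to X^{\rm sm}\quad\text{with}\quad f(\infty)=o,\qquad f^*D=\sum_{j=1}^{d_D}[p_{D,j}]\quad\text{for all }D\in\mathcal D.
\end{equation}

On the mirror side, let $\check G$ be the simply-connected group with the dual root system. It has subgroups $\check B,\check U,\check U_-$ and simple root subgroups $x_i(t),y_i(t)$. Put $\bar s_i=x_i(-1)y_i(1)x_i(-1)$, and let $\sigma$ be the involution of $\check G$ exchanging $x_i(t)$ and $y_i(t)$. A reduced expression $w=s_{i_\ell}\cdots s_{i_1}$ determines coroots $\cbeta_k=s_{i_1}\cdots s_{i_{k-1}}(\calpha_{i_k})$ and functions $z_k$ of $u\in\check U$, by
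\begin{equation}\label{e:zk}
uw\inv\check B=x_{i_1}(z_1)\bar s_{i_1}\cdots x_{i_\ell}(z_\ell)\bar s_{i_\ell}\check B.
\end{equation}
Each $z_k$ is a generalised minor, and we denote it also by $z_{w,\cbeta_k}$.

Fix reduced expressions of $w$ and $w_0v$. The mirror of $X$ is the open Richardson variety
\[
\check\Rich:=\check Uw\inv\check B/\check B\ \cap\ \check U_-v\inv\check B/\check B,
\]
whose points we write as $uw\inv\check B=u_-v\inv\check B$. Every $D\in\mathcal D$ is the birational image of a unique boundary divisor of $\XX^v_{w,B}$, and we define a regular function on $\check\Rich$ by
\[
\theta_D:=\begin{cases}
z_{w,\ceta}(u)&\text{if this divisor is }\XX^v_{ws_{\ceta},B},\\
z_{w_0v,\ceta}(\sigma(u_-))&\text{if this divisor is }\XX^{vs_{\ceta}}_{w,B}.
\end{cases}
\]
Our superpotential is $\Fcal_q:=\sum_{D\in\mathcal D}q_D\theta_D$. The variety $\check\Rich$ contains Zariski open algebraic tori \cite{Deo}. We choose any one of them and write $\CT$ for the constant term of a Laurent polynomial on it.

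\begin{mainthm}\label{mt:mirror}
Let $X$ be a projected Richardson variety of any Lie type. For every $d\in\NN^{\mathcal D}$ and every choice of distinct points $p_{D,j}$,
\[
N_X(d)=\CT\Big(\prod_{D\in\mathcal D}\theta_D^{d_D}\Big).
\]
Equivalently, $\sum_d N_X(d)\,q^d/d!=\CT(\exp\Fcal_q)$, where $d!=\prod_D d_D!$.
\end{mainthm}

For a Schubert variety the components of $\partial X$ are listed in \cite[Proposition~6.1]{LRY25}. They are indexed by the support $I_w$ of $w$ and by the set $\check R^+_{w,P}$ of positive coroots $\ceta$ for which $ws_{\ceta}$ lies in $W^P$ and has length $\ell(w)-1$. If $\chi_j$ is the character of $\check U_-$ with $\chi_j(y_i(t))=\delta_{ij}t$, then
\[
\Fcal_q=\sum_{j\in I_w}q_j\,\chi_j(u_-)+\sum_{\ceta\in\check R^+_{w,P}}q_{\ceta}\,z_{w,\ceta}(u).
\]
This formula is modelled on Rietsch's for $G/P$. We do not carry out a term-by-term comparison with the formulas of \cite{RW,LRY26}.

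\begin{remark}
Counts of the form \eqref{e:count} come from the Frobenius structure conjecture of Gross, Hacking and Keel \cite{GHK}. Keel and Yu \cite{KY} built a mirror algebra from them. For cluster varieties, such curve counts have been related to the theta functions of a scattering diagram \cite{Man21,KY}, and open Richardson varieties are cluster varieties \cite{CGGLSS,GLS}. These results give an abstract reason to expect some superpotential. Theorem~\ref{mt:mirror} determines one in closed Lie-theoretic form. Its proof uses neither cluster structures nor scattering diagrams.
\end{remark}

\subsection{}
Our second result shows that the numbers $N_X(d)$ are the right substitute for Gromov--Witten invariants. For a smooth projective variety $X'$ and a curve class $\beta$ with $k=-K_{X'}\cdot\beta\ge2$, let
\[
g_\beta(X'):=\langle\psi^{k-2}\,\pt\rangle^{X'}_{0,1,\beta}.
\]
The series $1+\sum_\beta g_\beta(X')\,t^{-K_{X'}\cdot\beta}$ is the \emph{quantum period} of $X'$.

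\begin{mainthm}\label{mt:period}
Suppose that the projected Richardson variety $X$ is Gorenstein Fano with terminal singularities. This holds for every Gorenstein Fano Schubert variety of simply-laced type.
\begin{enumerate}
\item If $X'\to X$ is a projective resolution contracting no divisor (for instance $X'=X$ when $X$ is smooth), and $D'$ denotes the strict transform of $D$, then
\[
1+\sum_\beta g_\beta(X')\prod_{D}q_D^{D'\cdot\beta}=\CT(\exp\Fcal_q).
\]
\item If a smooth Fano variety $X'$ is the general fibre of a flat projective family with special fibre $X$, then the quantum period of $X'$ is $\CT\big(\exp(t\sum_D\theta_D)\big)$.
\end{enumerate}
\end{mainthm}

Thus all the simply-laced Gorenstein Fano Schubert varieties characterised in \cite{LRY25} have a well-defined quantum period, and it is the period of an explicit Laurent polynomial.

\begin{remark}
For $X=G/P$ the results of \cite{MR,LT,Chow} are stronger, since they describe the whole quantum connection, which we do not consider. Mirrors for partial flag manifolds of type $A$ and for minuscule Schubert varieties have also been studied through toric degenerations \cite{BCKS,Miu}. For smooth Fano pairs, the relation between counts like $N_X(d)$ and quantum periods is due to Mandel \cite{Man19}, see also \cite{Joh}. Quantum periods of terminal Fano threefolds and their behaviour under smoothing are studied in \cite{HSY}.
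\end{remark}

\subsection{}
Theorem~\ref{mt:mirror} is deduced from a single statement about $G/B$. Let $H=\bigoplus_\gamma H_\gamma$ be the free abelian group on the Mirkovi\'c--Vilonen (MV) cycles, graded by sums $\gamma$ of simple coroots. There is an isomorphism $\Phi:H_\CC\to\CC[\check U]$. Any flag opposite to $o\in G/B$ realises the MV cycles of degree $\gamma$ as middle-dimensional subvarieties of the space of based maps $(\PP^1,\infty)\to(G/B,o)$ of degree $\gamma$. Two flags in general position therefore give an intersection number $(Y,Y')$, see Definition~\ref{d:pairing}.

\begin{mainthm}\label{mt:pairing}
For $Y,Y'\in H$ we have $(Y,Y')=\CT\big(\Phi(Y)(u)\,\Phi(Y')(\sigma(u_-))\big)$ on the mirror of $G/B$. Moreover $H_\CC$ is the Verma module of $\operatorname{Lie}\check G$ with highest weight $-\check\rho$, and its contravariant form on $H_\gamma$ is $(-1)^{|\gamma|}(\ ,\ )$, where $|\gamma|$ is the height of $\gamma$.
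\end{mainthm}

\begin{remark}
The algebra of MV cycles goes back to Anderson \cite{And}, and it was identified with $\CC[\check U]$ by Baumann, Kamnitzer and Knutson \cite{BKK}. Actions of the dual Lie algebra on the intersection cohomology of spaces of based maps were studied in \cite{FFKM} and by Braverman \cite{Bra}, who obtained the Shapovalov form from the equivariant Poincar\'e pairing. These works guided our argument. We need the action on the cycles themselves, in a form that controls actual intersection points, so we construct it directly.
\end{remark}

\subsection{}
The paper is organised as follows. Section~\ref{s:notation} fixes notation and records two general position lemmas. In Section~\ref{s:MV} we construct raising and lowering operators on $H$ and find the MV cycles that correspond to the functions $z_k$. In Section~\ref{s:pairing} we prove that these operators are adjoint for the intersection pairing. In Section~\ref{s:CT} we prove the same for the constant term pairing, and deduce Theorems~\ref{mt:mirror} and~\ref{mt:pairing}. Theorem~\ref{mt:period} is proved in Section~\ref{s:Fano}, and Section~\ref{s:examples} contains examples.

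\section{Notation}\label{s:notation}

We refer to \cite{Bri} for flag varieties, to \cite{Ful} for intersection theory and to \cite{Kol} for rational curves.

\subsection{Lie theory}\label{s:Lie}
The simple roots, simple coroots and fundamental weights of $G$ are $\alpha_i,\calpha_i,\omega_i$ for $i\in I$, and $\rho=\sum\omega_i$. The $\calpha_i$ are the simple roots of $\check G$, and $\check\rho$ is the sum of the fundamental weights $\check\omega_i$ of $\check G$. For $\gamma=\sum\gamma_i\calpha_i$ with $\gamma_i\in\NN$, we put $|\gamma|=\sum\gamma_i$ and let $K(\gamma)$ be the number of ways to write $\gamma$ as a sum of positive coroots. We grade $\CC[\check U]$ so that a coordinate on the root subgroup of $\cbeta$ has degree $\cbeta$. Then $\dim\CC[\check U]_\gamma=K(\gamma)$.

Let $w_0=s_{i_\nu}\cdots s_{i_1}$ be a reduced expression and $w_{(k)}=s_{i_k}\cdots s_{i_1}$. Every reduced expression of an element of $W$ occurs as some $w_{(k)}$. The positive coroots made negative by $w_{(k)}$ are $\cbeta_1,\dots,\cbeta_k$. Consequently
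\begin{equation}\label{e:convex}
m\cbeta_j\notin\NN\cbeta_1+\dots+\NN\cbeta_k\qquad\text{for }j>k,\ m>0.
\end{equation}
Put $x_{\cbeta_k}(t)=n_kx_{i_k}(t)n_k\inv$, where $n_k=\bar s_{i_1}\cdots\bar s_{i_{k-1}}$. Up to the sign of $t$, this parametrisation depends only on $\cbeta_k$. The functions \eqref{e:zk} are the coordinates in
\[
u=x_{\cbeta_1}(z_1)\cdots x_{\cbeta_\nu}(z_\nu).
\]
It follows that $z_k(u)=\Delta_{\check\omega_{i_k}}(n_k\inv u\,n_k\bar s_{i_k})$ is a generalised minor. It is therefore nonnegative on the Zariski dense semigroup $\check U_{\ge0}$ generated by the $x_i(t)$ with $t\ge0$ \cite{FZ}.

\subsection{Bott--Samelson and Richardson varieties}\label{s:BS}
For a flag $b=gB$ put $\XX_w(b)=g\XX_{w,B}$. The Bott--Samelson variety $S_w(b)$ of $w=s_{i_\ell}\cdots s_{i_1}$ consists of the chains of flags $(b=F_\ell,\dots,F_0)$ in which $F_k$ and $F_{k-1}$ are equal or in relative position $s_{i_k}$. The flag $F_0$ defines a resolution $S_w(b)\to\XX_w(b)$. The divisors $D_k=\{F_k=F_{k-1}\}$ cross normally and form a basis of the Picard group, and their complement is the open Schubert cell. The extremal section of the line bundle $\mathcal L_\lambda$ that is invertible on this cell has divisor $\sum_k\langle\lambda,\cbeta_k\rangle D_k$, and
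\begin{equation}\label{e:KBS}
-K_{S_w(b)}=\sum_k(|\cbeta_k|+1)D_k.
\end{equation}

For $v\le w$ put $\widetilde X^v_w=S_w(eB)\times_{G/B}S_{w_0v}(w_0B)$. This is a smooth projective compactification of the affine variety $\Rich^v_w$ and a resolution of $\XX^v_{w,B}$. Its boundary, the sum of the divisors $D_k$ of the two factors, is anticanonical and has simple normal crossings \cite[\S4.2]{Bri}. The strict transform of a boundary divisor $\XX^v_{ws_{\ceta},B}$ is the divisor $D_k$ of the first factor with $\cbeta_k=\ceta$, and similarly for the second factor. For $w\in W^P$ the map $\widetilde X^v_w\to\XX^v_{w,P}$ is birational and identifies $\Rich^v_w$ with the complement of $\partial X$ \cite{KLS}.

In particular, the logarithmic top forms on $\Rich^v_w$ make up a line $\CC\,\omega$, and $\omega$ has a simple pole along each boundary divisor. The restriction of $\omega$ to an open torus is again logarithmic, so it is a nonzero invariant form.

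\subsection{Rational curves through a general point}
The next two lemmas are standard, compare \cite[\S3]{KY}.

\begin{lemma}\label{l:general}
Let $X$ be $\XX^v_{w,P}$ or $\widetilde X^v_w$. Fix $d$, the points $p_{D,j}$, and a closed subset $A\subset X$ of codimension at least two. For general $o$, every map $f$ as in \eqref{e:count} avoids $A$, and $E=f^*T_X(-\log\partial X)$ is trivial.
\end{lemma}

\begin{proof}
Let $M$ be the scheme of maps satisfying \eqref{e:count} without the condition at $\infty$. It is of finite type because $\Rich^v_w$ is affine. Each $f\in M$ meets $\partial X$ transversally at smooth points, and its deformations are governed by the bundle $E$, which has degree $0$. By generic smoothness applied to a stratification of $M$, the map $H^0(E)\to E_\infty$ is surjective whenever $f(\infty)$ is general. Hence $E$ is trivial.

Where $E$ is trivial, $M$ is smooth of dimension $\dim X$ and the evaluation map $M\times\PP^1\to X$ is smooth. Among these maps, those meeting $A$ form a family of dimension less than $\dim X$. So none of them sends $\infty$ to a general point.
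\end{proof}

\begin{lemma}\label{l:noA1}
A morphism $\PP^1\setminus\{0\}\to\Rich^v_w$ sending $\infty$ to a very general point is constant.
\end{lemma}

\begin{proof}
Extend it to $f:\PP^1\to\widetilde X^v_w$. There are countably many possible contact orders with the boundary at $0$. Applying the previous argument to each of them shows that the pullback $E$ of the logarithmic tangent bundle is trivial. So the map $df:T_{\PP^1}(-\log0)=\mathcal O(1)\to E$ is zero.
\end{proof}

\section{The algebra of Mirkovi\'c--Vilonen cycles}\label{s:MV}

The main results of this section are Proposition~\ref{p:Verma}, which makes $H_\CC$ a Verma module, and Proposition~\ref{p:Theta}, which identifies the functions $z_k$ with MV cycles up to a scalar.

\subsection{Based quasimaps}
Fix opposite flags $o,b\in G/B$, and let $U_b$ be the unipotent radical of the stabiliser of $b$. Take weights with respect to the torus fixing $o$ and $b$ and the Borel subgroup fixing $o$. In the fundamental representation $V_i$ choose vectors $v_i,v_i'$ of weights $\omega_i$ and $\omega_i-\alpha_i$, and let $v_i^*,v_i'^*$ be the dual weight covectors.

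The \emph{zastava space} $Z^\gamma$ is the affine variety of tuples $\varphi=(\varphi_i)_{i\in I}$ of $V_i$-valued polynomials $\varphi_i(z)=v_iz^{\gamma_i}+(\text{lower terms})$ with values in the closure of $G\cdot(v_i)_{i\in I}$. Uniquely, $\varphi_i=P_i\psi_i$ with $P_i$ a monic polynomial and $\psi_i$ nowhere zero. We call $(P_i)$ the \emph{defect} of $\varphi$, and $\psi:(\PP^1,\infty)\to(G/B,o)$ its \emph{underlying map}. The locus $\Zo^\gamma$ without defect is the space of based maps of degree $\gamma$. It is smooth of dimension $2|\gamma|$.

Put $Q_i=v_i^*(\varphi_i)$ and $R_i=v_i'^*(\varphi_i)$. The monic polynomials $Q_i$ define a map $\pi:Z^\gamma\to\Aff^\gamma:=\prod_i\operatorname{Sym}^{\gamma_i}\Aff^1$, which we write as $\pi(\varphi)=\sum_i\calpha_i\dv(Q_i)$. We have $\varphi_i=Q_i\cdot n(z)v_i$ for a unique $n\in U_b(\CC(z))$. We use two known facts.

\begin{itemize}
\item[(F1)] (Factorisation \cite{FM,BFGM}, see also \cite[\S3]{BDF}.) Over pairs of disjoint divisors there is an isomorphism $(\varphi',\varphi'')\mapsto\varphi'*\varphi''$ from $Z^{\gamma'}\times Z^{\gamma''}$ to the pullback of $Z^{\gamma'+\gamma''}$. It is characterised by $Q_i=Q_i'Q_i''$, by $n\in U_b(\mathcal O_p)n'$ for $p\notin\pi(\varphi'')$, and by $n\in U_b(\mathcal O_p)n''$ for $p\notin\pi(\varphi')$. The rational function $R_i/Q_i$ is additive under $*$.
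\item[(F2)] (\cite{MV,BFGM}, \cite[\S14]{BFG}.) The central fibre $C^\gamma:=\Zo^\gamma\cap\pi\inv(\gamma[0])$ has pure dimension $|\gamma|$ and has $K(\gamma)$ irreducible components.
\end{itemize}

The components of $C^\gamma$ are the \emph{MV cycles} of degree $\gamma$, and $H_\gamma$ is the free abelian group they generate. It does not depend on $(o,b)$, since $G$ permutes such pairs transitively with connected stabiliser. We write $Y(p)$ for the translate of $Y$ lying over $\gamma[p]$.

At a simple root $r$ of $Q_i$ put
\[
\tau:=\operatorname{Res}_{z=r}R_i/Q_i.
\]
Then $Z^{\calpha_i}$ is the plane with coordinates $(r,\tau)$, and $\Zo^{\calpha_i}=\{\tau\ne0\}$. Let $\Xi_i$ be the unique MV cycle of degree $\calpha_i$.

Let $Z^\gamma_\bullet\subseteq Z^\gamma$ be the open set where the defect has total degree at most one. The complement of $\Zo^\gamma$ in it is the disjoint union of the sets $\partial_i=\Aff^1\times\Zo^{\gamma-\calpha_i}$, where $(c,\psi)$ has underlying map $\psi$ and $P_i=z-c$. We put $Q_j^\psi=v_j^*(\psi_j)$.

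\begin{lemma}\label{l:boundary}
The variety $Z^\gamma_\bullet$ is smooth and $\partial_i$ is a smooth divisor. Near a point $(c,\psi)\in\partial_i$ with $Q^\psi_j(c)\ne0$ for all $j$, the function $\tau$ at the root near $c$ is an equation of $\partial_i$. At such points
\begin{equation}\label{e:dtau}
d\tau=\epsilon\cdot\prod_{j\in I}Q^\psi_j(c)^{-\langle\alpha_i,\calpha_j\rangle},
\end{equation}
where $\epsilon$ is a section of the conormal bundle that is regular and nowhere zero on all of $\partial_i$.
\end{lemma}

\begin{proof}
If all $Q_j^\psi(c)\neq0$, then (F1) identifies $Z^\gamma$ \'etale locally with $Z^{\calpha_i}\times\Zo^{\gamma-\calpha_i}$, preserving $\tau$. The variety $Z^\gamma$ does not depend on $b$, and any $(c,\psi)$ satisfies this condition once $b$ is chosen opposite to $\psi(c)$. This proves the first two assertions.

Let $\varphi^t$ be a holomorphic curve through $(c,\psi)$, and let $\xi=\partial_t\varphi_i^t(c)|_{t=0}\in V_i$. For $(z,t)$ near $(c,0)$ choose $g(z,t)\in G$ holomorphically, with $\varphi^t_j=gv_j$ for $j\ne i$ and $\psi_j=g(z,0)v_j$ for all $j$. Then $g\inv\varphi_i^t$ lies in the plane spanned by $v_i,v_i'$, and it vanishes at $(c,0)$. With $g_0=g(c,0)$ we may therefore write
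\[
g_0\inv\xi\equiv\epsilon\,v_i'\pmod{v_i}.
\]
The coefficient $\epsilon$ is independent of $g_0$, and it vanishes on vectors tangent to $\partial_i$. So it defines a regular conormal section, which up to a constant does not depend on $b$.

Differentiating $Q_i(r)=0$ gives $dr=-v_i^*(\xi)/Q_i^\psi(c)$. Hence
\[
d\tau=\frac{v_i'^*(\xi)+v_i'^*(\psi_i(c))\,dr}{Q_i^\psi(c)}
=\epsilon\,\frac{(v_i^*\wedge v_i'^*)\big(g_0(v_i\wedge v_i')\big)}{Q_i^\psi(c)^2}.
\]
The vector $v_i\wedge v_i'$ is a highest weight vector of weight $2\omega_i-\alpha_i=-\sum_{j\ne i}\langle\alpha_i,\calpha_j\rangle\omega_j$, and $v_i^*\wedge v_i'^*$ is $U_b$-invariant. So the last numerator is $\prod_{j\ne i}Q_j^\psi(c)^{-\langle\alpha_i,\calpha_j\rangle}$, which proves \eqref{e:dtau}. Varying $b$ again shows that $\epsilon$ has no zeros.
\end{proof}

\subsection{Multiplication, raising and lowering}
Let $Y_1,\dots,Y_m$ be MV cycles of degrees $\gamma^{1},\dots,\gamma^{m}$ with sum $\gamma$. Let
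\[
\langle Y_1,\dots,Y_m\rangle\subset\Aff^m\times\Zo^\gamma
\]
be the closure of the family $Y_1(p_1)*\dots*Y_m(p_m)$ over distinct points $p_k$. By (F1) and (F2) all fibres of $\pi$ on $\Zo^\gamma$ have dimension $|\gamma|$. Hence this family meets the preimage of any affine subspace $L\subseteq\Aff^m$ properly, and every component of the intersection dominates $L$. The restriction of the family to $L$ is thus a well-defined cycle, and it can be computed over a dense open subset of $L$.

Define $Y_1\cdots Y_m\in H_\gamma$ as the restriction to $0\in\Aff^m$. By (F1), the restriction to $\{p_1=p_2\}$ is $\langle Y_1Y_2,Y_3,\dots,Y_m\rangle$. So $H$ is a commutative associative graded ring.

From now on a bar denotes closure in $Z_\bullet$, or in its product with an affine space.

\begin{defn}
Let $Y$ be an MV cycle of degree $\gamma$.
\begin{enumerate}
\item The intersection cycle $\partial_i\cdot\overline Y$ has dimension $|\gamma|-1$ and lies in $\{0\}\times C^{\gamma-\calpha_i}$. It defines an element $e_iY\in H_{\gamma-\calpha_i}$ with nonnegative coefficients.
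\item Let $\Ycal_i(Y)\subset\Aff^1\times\Zo^{\gamma+\calpha_i}$ be the closure of the family $Y*\Xi_i(r)$, $r\ne0$. On it, $\tau=R_i(r)/r^{\gamma_i}$ is invertible where $r\ne0$. Put
\[
\mathsf d_iY:=-\dv_{\Ycal_i(Y)}(\tau)\in H_{\gamma+\calpha_i},\qquad f_iY:=\mathsf d_iY+\Xi_iY.
\]
\end{enumerate}
We extend $e_i,\Ycal_i,\mathsf d_i,f_i$ linearly.
\end{defn}

Let $\Sigma_i(Y)\cong\Aff^1\times Y$ be the subvariety $\{(r,(c,\psi))\mid c=r,\ \psi\in Y\}$ of $\Aff^1\times\partial_i$. On $\overline{\Ycal_i(Y)}$ we have
\begin{equation}\label{e:divs}
\dv(\tau)=\Sigma_i(Y)-\overline{\mathsf d_iY},\qquad
\partial_j\cdot\overline{\Ycal_i(Y)}=\Ycal_i(e_jY)+\delta_{ij}\Sigma_i(Y),
\end{equation}
where $\Ycal_i(e_jY)$ is placed in $\Aff^1\times\partial_j$ at $c=0$. Over $r\ne0$ both formulas follow from (F1). There are no further components inside the boundary over $r=0$, because that locus has dimension at most $|\gamma|$, while $\dim\Ycal_i(Y)=|\gamma|+2$.

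\begin{lemma}\label{l:relations}
Each $e_j$ is a derivation of $H$. On $H_\gamma$ we have
\[
[e_j,\mathsf d_i]=\delta_{ij}\langle\alpha_i,\gamma\rangle,\qquad [e_j,f_i]=\delta_{ij}(\langle\alpha_i,\gamma\rangle+1).
\]
\end{lemma}

\begin{proof}
The cycle $\partial_j\cdot\overline{\langle Y_1,Y_2\rangle}$ has all its components dominant over $\Aff^2$, again by (F1) and (F2). By (F1) it is therefore $\langle e_jY_1,Y_2\rangle+\langle Y_1,e_jY_2\rangle$, with the two terms placed at $c=p_1$ and $c=p_2$. Restricting to $p_1=p_2=0$ gives the Leibniz rule, since proper intersections on a smooth variety commute.

For the commutator, work on an open set where $\partial_j$ has an equation $h$. We use the reciprocity law for tame symbols \cite{Kat}: the divisors of the tame symbols of $\{\tau,h\}$ along all prime divisors of $\overline{\Ycal_i(Y)}$ add up to zero. By \eqref{e:divs} there are three kinds of contributions.
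\begin{itemize}
\item Along $\Ycal_i(e_jY)$ the function $\tau$ is generically a unit. It restricts to the function $\tau$ of the underlying map, because $R_i/Q_i$ does not see the defect. The contribution is $-\mathsf d_ie_jY$.
\item Along $\overline{\mathsf d_iY}$ the function $h$ is generically a unit. The contribution is $\partial_j\cdot\overline{\mathsf d_iY}=e_j\mathsf d_iY$.
\item If $j\ne i$, then $\Sigma_i(Y)$ misses $\partial_j$ and contributes nothing. If $j=i$, both $\tau$ and $h$ are uniformisers along $\Sigma_i(Y)$, and the symbol is $-\tau/h$. For $\psi\in Y$ we have $Q^\psi_k(r)=r^{\gamma_k}$, so by \eqref{e:dtau} its divisor is $-\langle\alpha_i,\gamma\rangle Y$.
\end{itemize}
This proves the first relation. The second follows since $e_j\Xi_i=\delta_{ij}$.
\end{proof}

\begin{prop}\label{p:Verma}
The operators $e_i$ and $-f_i$ make $H_\CC$ the irreducible Verma module of $\operatorname{Lie}\check G$ with highest weight $-\check\rho$ and highest weight vector $1$. There is an isomorphism of graded algebras $\Phi:H_\CC\to\CC[\check U]$ with
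\[
\Phi(e_ia)(u)=\tfrac{d}{dt}\big|_{t=0}\Phi(a)(x_i(t)u).
\]
It takes each MV cycle to a function that is nonnegative on $\check U_{\ge0}$.
\end{prop}

\begin{proof}
Let $h_i$ act on $H_\gamma$ by $-\langle\alpha_i,\gamma\rangle-1$. By Lemma~\ref{l:relations}, the operators $e_i,-f_i,h_i$ satisfy the Chevalley relations of $\operatorname{Lie}\check G$, apart possibly from the Serre relations. The Lie algebra presented without the Serre relations has a unique irreducible module of highest weight $-\check\rho$. This module is the Verma module of $\operatorname{Lie}\check G$, which is irreducible for that weight. So the submodule generated by $1$ surjects onto the Verma module. Its weight spaces have dimension $K(\gamma)$, which equals the rank of $H_\gamma$ by (F2). The first assertion follows.

Hence $\check U$ acts on $H_\CC$, with $x_i(t)$ acting as the algebra automorphism $\exp(te_i)$. Let $\iota$ be the anti-automorphism of $\check U$ fixing all $x_i(t)$. Define $\Phi(a)(u)$ as the degree zero component of $\iota(u)a$. Then $\Phi$ is a homomorphism of graded algebras satisfying the stated formula. It is injective because only constants are killed by all the $e_i$, and it is bijective by counting dimensions. Nonnegativity holds because the $e_i$ have nonnegative matrices.
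\end{proof}

\subsection{Cycles attached to a reduced expression}\label{s:Theta}
Fix $w_0=s_{i_\nu}\cdots s_{i_1}$ and put $S=S_{w_0}(b)$. Let $(b=b_\nu,\dots,b_0=o)$ be the unique point of $S$ over $o$. Every $\varphi\in\Zo^\gamma$ has a unique lift $\tilde\varphi:\PP^1\to S$, and $\pi(\varphi)=\sum_k\cbeta_k\,\tilde\varphi^*D_k$. We call $a=(\deg\tilde\varphi^*D_k)_k\in\NN^\nu$ the \emph{class} of $\varphi$, so that $\gamma=\sum a_k\cbeta_k$. A morphism from $\PP^1$ to a Schubert cell is constant, and therefore
\begin{equation}\label{e:support}
a_j=0\text{ for all }j>k\quad\iff\quad\varphi(\PP^1)\subseteq\XX_{w_{(k)}}(b_k).
\end{equation}
In this case $\tilde\varphi$ takes values in $S_{w_{(k)}}(b_k)\subseteq S$.

Let $M_a$ be the space of based maps to $S$ of class $a$. The bundle $E=\tilde\varphi^*T_S(-\log\sum D_k)$ is generically generated by the vector fields of $\operatorname{Lie}U_b$, and it has degree $|\gamma|$ by \eqref{e:KBS}. So $H^1(E(-\infty))=0$. It follows that the map
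\[
M_a\to\prod_k\operatorname{Sym}^{a_k}\Aff^1,\qquad\tilde\varphi\mapsto(\tilde\varphi^*D_k)_k,
\]
is smooth of relative dimension $|\gamma|$, with relative tangent space $H^0(E(-\infty))$.

Its fibre over $0$ is nonempty. To see this, take a formal arc in $S$ with contact orders $a$, and write its image as $n(z)o$ with $n\in U_b(\CC((z)))$. Factor $n=n_+n_-$ with $n_+\in U_b(\CC[[z]])$, $n_-\in U_b(\CC[z\inv])$ and $n_-(\infty)=1$. Since $U_b$ preserves each $D_k$, the map $n_-(z)o$ lies in this fibre.

Thus the classes cut $C^\gamma$ into $K(\gamma)$ nonempty pieces of pure dimension $|\gamma|$. By (F2) their closures $Y_a$ are exactly the MV cycles. Let $\Theta_k\in H_{\cbeta_k}$ be the MV cycle of the $k$-th unit vector. The right side of \eqref{e:support} is a closed condition, so by \eqref{e:convex} \emph{every} point of $\Theta_k$ has this unit vector as its class.

Put $m=\sum a_k$, and let $\Ycal^a\subset\Aff^m\times\Zo^\gamma$ be the family $\langle\Theta_1,\dots,\Theta_\nu\rangle$ with $\Theta_k$ repeated $a_k$ times. Let $\widetilde M_a$ be the pullback of $M_a$ to $\Aff^m$.

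\begin{lemma}\label{l:PBW}
The natural map identifies $\widetilde M_a$ with an open subset of $\Ycal^a$ containing all fibres over distinct points. Moreover $H$ is the polynomial ring $\ZZ[\Theta_1,\dots,\Theta_\nu]$.
\end{lemma}

\begin{proof}
By (F1), the operation $*$ preserves contact orders with the $D_k$. So $\widetilde M_a\to\Aff^m\times\Zo^\gamma$ is a bijection onto $\Ycal^a$ over distinct points. As $\widetilde M_a$ is smooth over $\Aff^m$, its whole image lies in $\Ycal^a$. The map is injective and unramified, because $S\to G/B$ is an isomorphism near $o$.

Fix an ample line bundle on $S$. In a one-parameter family of based maps, the limiting stable map to $S\times\PP^1$ is the lift of the limiting map together with some bubbles. So the degree of the lift can only drop under specialisation, and it stays the same exactly when the lifts converge. Hence the locus of class $a$ is open in $\Ycal^a$, the scheme $\widetilde M_a$ is proper over it, and all other points have classes of smaller degree. A proper, bijective and unramified map onto a reduced scheme is an isomorphism, which proves the first assertion.

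Restricting to $0\in\Aff^m$ now shows that $\prod_k\Theta_k^{a_k}$ is $Y_a$ plus a combination of cycles $Y_{a'}$ with $a'$ of smaller degree. So these monomials form a basis of $H$.
\end{proof}

\begin{prop}\label{p:Theta}
We have $\Phi(\Theta_k)=c(\cbeta_k)\,z_k$, where $c(\cbeta)>0$ depends only on the coroot $\cbeta$ and not on the reduced expression.
\end{prop}

We show in Section~\ref{s:proof} that $c(\cbeta)=1$.

\begin{proof}
Applying operators $e_i$ to $\Theta_k$ gives cycles of maps into $\XX_{w_{(k)}}(b_k)$. By \eqref{e:support}, their degrees lie in $\NN\cbeta_1+\dots+\NN\cbeta_k$. By \eqref{e:convex} and the definition of $\Phi$, it follows that $\Phi(\Theta_k)(u\,x_{\cbeta_j}(t))=\Phi(\Theta_k)(u)$ for $j>k$. So $\Phi(\Theta_k)$ is a polynomial in $z_1,\dots,z_k$ of degree $\cbeta_k$. By \eqref{e:convex} it is $c\,z_k$ for a scalar $c$, and $c>0$ because both functions are nonnegative on $\check U_{\ge0}$.

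Let $H_+$ be the ideal of elements of positive degree. By Lemma~\ref{l:PBW}, $\Theta_k$ generates $(H_+/H_+^2)_{\cbeta_k}\cong\ZZ$. So up to sign, the differential of $\Phi(\Theta_k)$ at the identity depends only on $\cbeta_k$. The same is true of $z_k$ by Section~\ref{s:Lie}, and hence of $c$.
\end{proof}

\section{The intersection pairing}\label{s:pairing}

In this section $o\in\Rich^e_{w_0}$ is a point satisfying Lemma~\ref{l:noA1}. It is opposite to both $b^+=eB$ and $b^-=w_0B$. The constructions of Section~\ref{s:MV} for these two flags take place in the same space $Z^\gamma$, and we distinguish them by superscripts $\pm$.

\begin{lemma}\label{l:finite}
The map $(\pi^+,\pi^-):Z^\gamma\to\Aff^\gamma\times\Aff^\gamma$ is finite.
\end{lemma}

\begin{proof}
Rescaling $z$ makes this a map of positively graded cones, so it suffices to show that the fibre over the origin is the vertex. The underlying map of a point of this fibre sends $\PP^1\setminus\{0\}$ into $\Rich^e_{w_0}$, and is therefore constant. Hence $\varphi_i=v_iz^{\gamma_i}$.
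\end{proof}

The defect of $\varphi$ is contained in both $\pi^+(\varphi)$ and $\pi^-(\varphi)$. So the fibres over pairs of disjoint divisors lie in the smooth variety $\Zo^\gamma$.

\begin{defn}\label{d:pairing}
For $Y,Y'\in H_\gamma$, let $(Y,Y')$ be the degree of the zero-cycle $Y^+(1)\cdot Y'^-(0)$ on $\Zo^\gamma$. Elements of different degrees are declared orthogonal.
\end{defn}

Consider two families $\langle Y_1,\dots,Y_m\rangle^+$ and $\langle Y'_1,\dots,Y'_{m'}\rangle^-$ of the same total degree. By Lemma~\ref{l:finite}, their intersection is finite over the connected open set of those $(p,r)\in\Aff^m\times\Aff^{m'}$ with $p_k\ne r_l$ for all $k,l$. Conservation of number \cite[\S10.2]{Ful} gives, for all such $(p,r)$,
\begin{equation}\label{e:conservation}
\deg\big(\langle Y_1,\dots,Y_m\rangle^+_p\cdot\langle Y_1',\dots,Y'_{m'}\rangle^-_r\big)=(Y_1\cdots Y_m,\ Y'_1\cdots Y'_{m'}).
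\end{equation}

\begin{prop}\label{p:adjoint}
For all $Y,Y'\in H$ and $i\in I$ we have $(e_iY,Y')=(Y,f_iY')$.
\end{prop}

\begin{proof}
We may assume that $Y$ and $Y'$ are MV cycles of degrees $\gamma$ and $\gamma-\calpha_i$. In the smooth variety $\Aff^1\times Z^\gamma_\bullet$, with coordinate $r$ on $\Aff^1$, consider
\[
\mathcal A=\Aff^1\times\overline{Y^+(1)}\qquad\text{and}\qquad\mathcal B=\overline{\Ycal_i(Y')^-}.
\]
On $\mathcal A\cap\mathcal B$ we have $\pi^+=\gamma[1]$ and $\pi^-=(\gamma-\calpha_i)[0]+\calpha_i[r]$. Any point of $Z^\gamma$ satisfying these equations lies in $Z^\gamma_\bullet$, and has no defect unless $r=1$. So $\mathcal A\cap\mathcal B$ is finite over $\Aff^1$ by Lemma~\ref{l:finite}. The intersection is thus proper, and $\Gamma=\mathcal A\cdot\mathcal B$ is a one-cycle whose components are finite over $\Aff^1$. The function $\tau=R_i^-(r)/r^{\gamma_i-1}$ is invertible on $\Gamma$ away from $r=0,1$. We compute the degree of its divisor in two ways.

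First let $r\to\infty$ along a branch of $\Gamma$. The rescaled quasimap $(r^{-\gamma_j}\varphi_j(rz))_j$ has
\[
\pi^+=\gamma[1/r],\qquad\pi^-=(\gamma-\calpha_i)[0]+\calpha_i[1],\qquad R_i^-(1)=\tau/r.
\]
By Lemma~\ref{l:finite} it converges in $Z^\gamma$. The limit has $\pi^+=\gamma[0]$, so it has no defect at $1$, and (F1) gives $R_i^-(1)\ne0$. Hence $\tau/r$ has neither zeros nor poles at the points at infinity of $\Gamma$. Therefore
\[
\deg\dv_\Gamma(\tau)=\deg\dv_\Gamma(r)=(Y,\Xi_iY').
\]

Second, all the intersections involved are proper, so \eqref{e:divs} gives
\[
\dv_\Gamma(\tau)=\mathcal A\cdot\dv_{\mathcal B}(\tau)=\mathcal A\cdot\Sigma_i(Y')^--\mathcal A\cdot\overline{\mathsf d_iY'}^{\,-}.
\]
The last term lies over $r=0$ and has degree $(Y,\mathsf d_iY')$. The first term is the intersection in $Z^\gamma_\bullet$ of $\overline{Y^+(1)}$ with the subvariety $\Aff^1\times Y'^-(0)$ of $\partial_i$. We may compute it inside $\partial_i$, where $\partial_i\cdot\overline{Y^+(1)}=\{1\}\times(e_iY)^+(1)$. So its degree is $(e_iY,Y')$.

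Comparing the two computations gives $(e_iY,Y')=(Y,\mathsf d_iY'+\Xi_iY')$.
\end{proof}

By Proposition~\ref{p:Verma}, the operators $f_i$ generate $H_\CC$ from $1$. The pairing is therefore the only bilinear form on $H_\CC$ satisfying
\begin{equation}\label{e:unique}
(e_ia,a')=(a,f_ia'),\qquad(1,1)=1,\qquad(H_+,1)=0.
\end{equation}
In particular it does not depend on $o$.

\section{Constant terms and the mirror theorem}\label{s:CT}

\subsection{The constant term pairing}
We now identify $H_\CC$ with $\CC[\check U]$ by means of $\Phi$. For $w\in W$, let $\CC[\check U]^w$ be the subalgebra of functions depending only on $uw\inv\check B$. If $a\in\CC[\check U]^w$ and $a'\in\CC[\check U]^{w_0v}$, then $a(u)\,a'(\sigma(u_-))$ is a regular function on $\check\Rich$, which we denote by $a\boxtimes a'$.

\begin{prop}\label{p:CT}
For all $v\le w$, $a\in\CC[\check U]^w$ and $a'\in\CC[\check U]^{w_0v}$, we have $\CT(a\boxtimes a')=(a,a')$.
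\end{prop}

\begin{proof}
Write $\check\Rich(v,w)$ for $\check\Rich$, and let $\omega$ be its logarithmic volume form. Let $J$ be any linear functional on its top de Rham cohomology with $J(\omega)=1$. We show that
\begin{equation}\label{e:J}
J\big((a\boxtimes a')\,\omega\big)=(a,a').
\end{equation}
This suffices, since by Section~\ref{s:BS} the constant term is the normalised integral against $\omega$ over a compact torus.

Suppose first that $(v,w)=(e,w_0)$. We check the conditions \eqref{e:unique} for the left side of \eqref{e:J}. The maximal torus of $\check G$ acts trivially on cohomology and fixes $\omega$, which gives the last two conditions.

Let $E_i$ and $F_i$ be the vector fields on $\check G/\check B$ generated by $x_i(t)$ and $y_i(t)$. On the functions $a(u)$, the field $E_i$ acts as $e_i$. On the functions $a'(\sigma(u_-))$, the field $F_j$ acts as $e_j$, while $E_i$ raises the degree by $\calpha_i$ and $[F_j,E_i]$ acts in degree $\gamma$ as $-\delta_{ij}\langle\alpha_i,\gamma\rangle$. By Lemma~\ref{l:relations}, the operator $E_i+\mathsf d_i$ on these functions commutes with all $e_j$. It raises degrees, and only constants are killed by all $e_j$, so it vanishes by induction on the degree. Thus $E_i$ acts on $a'$ as $-\mathsf d_i$.

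Up to a scalar $\omega=du/\prod_j\Delta_j$, where $du$ is the invariant form on $\check U$ and $\Delta_j=\Delta_{\check\omega_j}(u\bar w_0)$. On a highest weight vector of weight $\check\omega_j$, the element $u\bar w_0$ acts as $\Delta_j\cdot u_-$. Hence $E_i\Delta_j=\delta_{ij}\chi_i(u_-)\Delta_j$. Also $\chi_i(u_-)=\Xi_i(\sigma(u_-))$. So the Lie derivative of $(a\boxtimes a')\omega$ along $E_i$ is
\[
\big(e_ia\boxtimes a'-a\boxtimes\mathsf d_ia'-a\boxtimes\Xi_ia'\big)\,\omega=\big(e_ia\boxtimes a'-a\boxtimes f_ia'\big)\,\omega.
\]
This form is exact, which gives the first condition in \eqref{e:unique}.

For general $(v,w)$ we use descending induction on $\ell(w)-\ell(v)$. If $w\ne w_0$, choose $i$ with $w'=s_iw>w$. The union of the Schubert cells of $w\inv s_i$ and $w\inv$ is a $\check B$-stable $\PP^1$-bundle over the second cell, and $a$ is a regular function on it. Intersecting with the opposite cell shows that $\check\Rich(v,w')\cup\check\Rich(v,w)$ is smooth, that $\check\Rich(v,w)$ is a smooth divisor in it, and that $a\boxtimes a'$ is regular on it.

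By Section~\ref{s:BS}, the logarithmic form $\omega'$ of $\check\Rich(v,w')$ has a simple pole along this divisor and its residue is logarithmic. We scale $\omega'$ so that the residue is $\omega$. Then $(a\boxtimes a')\omega'$ has residue $(a\boxtimes a')\omega$, and \eqref{e:J} follows from the induction hypothesis for $J\circ\operatorname{Res}$. If $v\ne e$, the same argument applies with $v'=s_iv<v$ and the opposite cells.
\end{proof}

Propositions~\ref{p:Verma}, \ref{p:adjoint} and~\ref{p:CT} together prove Theorem~\ref{mt:pairing}.

\subsection{Proof of Theorem~\ref{mt:mirror}}\label{s:proof}
Let $\widetilde X=\widetilde X^v_w$ be defined by the chosen reduced expressions of $w$ and $w_0v$, of lengths $\ell$ and $\ell'$. Assign $d_D$ to the strict transform of $D$, and $0$ to every other boundary divisor. This gives vectors $a^+\in\NN^\ell$ and $a^-\in\NN^{\ell'}$.

The map $\widetilde X\to X$ is an isomorphism outside a subset of codimension at least two in $X$. Its exceptional locus consists of divisors that were assigned $0$ and of a subset of codimension at least two. Applying Lemma~\ref{l:general} to both varieties gives $N_X(d)=N_{\widetilde X}(a^+,a^-)$.

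Extend both reduced expressions to $w_0$, and extend $a^\pm$ by zeros. Given flags $b^+,b^-$ opposite to a flag $o$, the chains of Section~\ref{s:Theta} provide a triple $(b^+_\ell,o,b^-_{\ell'})$ in which $o$ has relative positions $w$ and $w_0v$ to the outer flags. This defines a surjective $G$-equivariant morphism, with irreducible fibres, between the two irreducible varieties of such triples. In each variety the outer flags are opposite on a nonempty open set, because $v\le w$. So for very general $o\in\Rich^v_w$ we may choose $b^\pm$ such that $(b^+_\ell,b^-_{\ell'})=(eB,w_0B)$ and $(b^+,o,b^-)$ is conjugate to a triple as in Section~\ref{s:pairing}. It is enough to treat such $o$, since the count is a constructible function of $o$.

Let $p^\pm$ be the tuples of points $p_{D,j}$ belonging to the two factors. By Lemma~\ref{l:PBW} and \eqref{e:support}, the fibre $(\Ycal^{a^+})^+_{p^+}$ is the smooth variety of based maps to $S_w(eB)$ with the prescribed divisors. Likewise $(\Ycal^{a^-})^-_{p^-}$ consists of the based maps to $S_{w_0v}(w_0B)$ with the prescribed divisors. Their common points are exactly the maps $f$ counted by $N_{\widetilde X}(a^+,a^-)$. There are none if the two total degrees differ.

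A common tangent vector at $f$ is a section of $f^*T_{\widetilde X}(-\log\partial\widetilde X)$ vanishing at $\infty$. It is zero by Lemma~\ref{l:general}, so the intersection is transverse. Let $\Theta_k^\pm$ be the cycles of the two reduced expressions, and let $\ceta_D$ be the coroot labelling $D$. Then \eqref{e:conservation} and Propositions~\ref{p:Theta} and~\ref{p:CT} give
\begin{equation}\label{e:almost}
N_X(d)=\Big(\prod_k(\Theta_k^+)^{a_k^+},\ \prod_k(\Theta_k^-)^{a_k^-}\Big)=\prod_Dc(\ceta_D)^{d_D}\cdot\CT\Big(\prod_D\theta_D^{d_D}\Big).
\end{equation}

It remains to show that $c(\cbeta)=1$ for $\cbeta=\cbeta_k$. Apply \eqref{e:almost} with $P=B$, $v=w_{(k-1)}$ and $w=w_{(k)}$. Then $X\cong\PP^1$, both boundary points are labelled by $\cbeta$, and $N_X(1,1)=1$. The mirror consists of the points $x_{\cbeta}(t)w\inv\check B=\sigma(x_{\cbeta}(\pm t\inv))v\inv\check B$ with $t\ne0$, and the two functions $\theta_D$ are $t$ and $\pm t\inv$. Hence $1=\pm c(\cbeta)^2$. Since $c(\cbeta)>0$, we get $c(\cbeta)=1$. \qed

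\section{Quantum periods of Fano Schubert varieties}\label{s:Fano}

We prove Theorem~\ref{mt:period} by expressing each of the quantities in it as the volume of a cone of based maps.

\subsection{Cones of based maps}
In this subsection $X$ is any Gorenstein Fano variety with terminal singularities, and $o\in X$ is a very general point. Embed $X\subset\PP(V)$ by $-mK_X$, and choose a vector $\hat o$ over $o$. Let $\mathbf A_k$ be the space of $V$-valued polynomials $\hat o\,z^{mk}+(\text{lower terms})$, positively graded by rescaling $z$. It contains, as a locally closed subscheme, the space $M_k$ of based maps $\PP^1\to X^{\rm sm}$ of anticanonical degree $k$.

For a graded closed subscheme $Z\subseteq\mathbf A_k$ of dimension at most $k$ with Hilbert series $h_Z$, put
\[
\vol(Z)=\lim_{t\to1}(1-t)^kh_Z(t).
\]
This depends only on the $k$-cycle of $Z$. In localised $\CC^*$-equivariant homology that cycle equals $\vol(Z)\hbar^{-k}$ times the class of the vertex.

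Consider genus zero stable maps to $X\times\PP^1$ of degree $(k,1)$ that pass through $(o,\infty)$ and have no bubble over $\infty$. Such a map consists of a based map $f$ and trees of degrees $k_j>0$ attached over points $c_j$. Givental's contraction \cite{Giv} sends it to $f\cdot\prod_j(z-c_j)^{mk_j}\in\mathbf A_k$. This is a proper morphism, and we denote its image by $\mathbf S_k$.

\begin{lemma}\label{l:dimension}
The scheme $M_k$ is smooth of pure dimension $k$, and $\dim(\mathbf S_k\setminus M_k)<k$.
\end{lemma}

\begin{proof}
Take a resolution $\hat X\to X$ that is an isomorphism over $X^{\rm sm}$ and whose exceptional locus is a divisor. As $o$ is very general, the lift $\hat f$ of any based map $f$ is free \cite[II.3.11]{Kol}. So the based maps near $\hat f$ form a smooth space of dimension $-K_{\hat X}\cdot\hat f$. Since $X$ is terminal, this number is at most $-K_X\cdot f$, with equality exactly when $f$ avoids the singular locus. This deals with stable maps without bubbles.

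If $f$ is nonconstant then $-K_{\hat X}\cdot\hat f\ge2$. So the closed set swept out by rational curves of degree one does not contain $o$. For a given $f$, a point $c_j$ with $k_j=1$ therefore has only finitely many possible positions. Each $c_j$ thus contributes at most $k_j-1$ parameters, while $f$ contributes at most $k-\sum k_j$.
\end{proof}

\begin{lemma}\label{l:GW}
Let $X'\to X$ be a projective resolution contracting no divisor, and let $\beta$ be a class with $-K_{X'}\cdot\beta=k\ge2$. Let $M_\beta\subseteq M_k$ consist of the maps whose lift has class $\beta$. Then $g_\beta(X')=\vol(\overline{M_\beta})$.
\end{lemma}

\begin{proof}
We follow the localisation argument of \cite{Giv,Bra}. Let $\mathcal G$ be the space of genus zero stable maps to $X'\times\PP^1$ of class $(\beta,1)$ through $(o,\infty)$ with no bubble over $\infty$. It has virtual dimension $k$. Its $\CC^*$-fixed locus is the fibre over $o$ of the evaluation map on $\overline{\mathcal M}_{0,1}(X',\beta)$, and the virtual normal bundle has Euler class $\hbar(\hbar-\psi)$. By virtual localisation \cite{GP}, the pushforward of $[\mathcal G]^{\rm vir}$ along the proper map $\mathcal G\to\mathbf A_k$ is $g_\beta(X')\hbar^{-k}$ times the class of the vertex.

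On the other hand, this pushforward is a $k$-dimensional class supported on $\mathbf S_k$. Since $X'\to X$ is an isomorphism over $X^{\rm sm}$, the preimage of $M_k$ in $\mathcal G$ is $M_\beta$, and there the obstructions vanish. By Lemma~\ref{l:dimension} the pushforward is $[\overline{M_\beta}]$.
\end{proof}

\begin{lemma}\label{l:smoothing}
If the smooth Fano variety $X'$ is a smoothing of $X$, then the coefficient of $t^k$ in its quantum period is $\vol(\overline{M_k})$.
\end{lemma}

\begin{proof}
We may assume that the family $\{X_s\}$ lies over a smooth curve, with $X_0=X$, and is embedded in $\PP(V)$ by $-mK$. The non-free rational curves in the fibres $X_s$, $s\neq0$, lie in countably many proper subvarieties of the total space, none of which contains $X_0$. Choose $o$ outside these, and extend it to a section after an \'etale base change.

The free based maps of degree $k$ to the varieties $X_s^{\rm sm}$ form a scheme that is smooth over the curve. Its closure in the family of spaces $\mathbf A_k$ is flat and graded, so all its fibres have the same volume. For very general $s$, this volume is the required coefficient, by Lemma~\ref{l:GW} applied to $X_s$. The fibre at $0$ lies in $\mathbf S_k$ by properness of stable maps, and it contains $M_k$ as an open subscheme. By Lemma~\ref{l:dimension} its volume is $\vol(\overline{M_k})$.
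\end{proof}

\subsection{Proof of Theorem~\ref{mt:period}}
Now let $X$ be a projected Richardson variety as in the theorem. The divisor $m\,\partial X$ is a hyperplane section. Its equation, normalised at $\hat o$, takes a point of $\mathbf S_k$ to $Q^m$ for a monic polynomial $Q$ of degree $k$. The coefficients of $Q$ are polynomials in those of $Q^m$. So we obtain a graded morphism $\mathbf S_k\to\operatorname{Sym}^k\Aff^1$ extending $f\mapsto f^*\partial X$. By Lemma~\ref{l:noA1} its fibre over the origin is the vertex, so it is finite.

For $d\in\NN^{\mathcal D}$ with $\sum d_D=k$, let $M_d\subseteq M_k$ be the union of the components on which $\deg f^*D=d_D$ for all $D$. There are $k!/d!$ ways to distribute $k$ general points among the divisors $D$. So the map has degree $N_X(d)\,k!/d!$ on $\overline{M_d}$. The coordinates on $\operatorname{Sym}^k\Aff^1$ have degrees $1,\dots,k$, and hence
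\[
\vol(\overline{M_d})=N_X(d)/d!.
\]
Parts (1) and (2) now follow from Theorem~\ref{mt:mirror} together with Lemmas~\ref{l:GW} and~\ref{l:smoothing}. The remaining assertion is the next lemma. \qed

\begin{lemma}
A Gorenstein Schubert variety $\XX_{w,P}$ of simply-laced type is terminal.
\end{lemma}

\begin{proof}
Let $\mathcal L_\lambda$ be the anticanonical bundle and put $\mu=\lambda-\rho$. By \cite[\S6]{LRY25} we have $\langle\mu,\ceta\rangle=1$ for $\ceta\in\check R^+_{w,P}$, and $\langle\mu,\calpha_j\rangle=-1$ for the simple coroots $\calpha_j$ of the Levi factor of $P$. By \eqref{e:KBS}, the discrepancy of the divisor $D_k$ of the Bott--Samelson resolution is $\langle\mu,\cbeta_k\rangle-1$. This divisor is exceptional exactly when $\cbeta_k\notin\check R^+_{w,P}$.

If $\ceta\in\check R^+_{w,B}\setminus\check R^+_{w,P}$, then $\ceta+\calpha_j\in\check R^+_{w,B}$ for one of these $\calpha_j$, by the proof of \cite[Lemma~5.15]{LRY25}. Descending induction on the height gives $\langle\mu,\ceta\rangle=\langle\mu,\ceta+\calpha_j\rangle+1\ge2$. Any $\cbeta_k\notin\check R^+_{w,B}$ is a sum of at least two elements of $\check R^+_{w,B}$ by \cite[Corollary~3.5]{LRY25}, so again $\langle\mu,\cbeta_k\rangle\ge2$. All exceptional divisors of this resolution therefore have positive discrepancy.
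\end{proof}

\section{Examples}\label{s:examples}

For a Schubert variety with $w=s_{i_\ell}\cdots s_{i_1}$ we use the torus $u_-=y_{i_1}(t_1)\cdots y_{i_\ell}(t_\ell)$. There $\chi_j=\sum_{i_k=j}t_k$. The $z_k$ are computed by repeated use of the identity
\[
y_i(t)=x_i(t\inv)\,\bar s_i\,\alpha_i(t)\,x_i(t\inv),
\]
in which $\alpha_i$ is viewed as a cocharacter of $\check G$. We write $\Fcal=\sum_D\theta_D$.

\begin{example}
In type $D_4$ let $G/P$ be the six-dimensional quadric and $w=s_2s_3s_4s_2s_1$, where $2$ is the central node. Then $\XX_{w,P}$ is the cone over a four-dimensional quadric. It is singular and factorial, so it has no small resolution. We find
\[
\Fcal=t_1+\dots+t_5+\frac{t_2+t_5}{t_1t_2t_3t_4t_5},\qquad
\CT(e^{t\Fcal})=\sum_{k\ge0}\frac{(2k)!}{(k!)^7}\,t^{5k}.
\]
This is the quantum period of the smooth five-dimensional quadric, in agreement with Theorem~\ref{mt:period}(2).
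\end{example}

\begin{example}
In type $A_4$ let $w=s_3s_4s_1s_2s_3$. By \cite[Example~7.1]{LRY25}, the singular variety $\XX_{w,B}$ is Gorenstein Fano and not factorial, and all five inversions of $w$ lie in $\check R^+_{w,B}$. So its Bott--Samelson resolution contracts no divisor. By Theorem~\ref{mt:period}(1), the quantum period of this resolution is $\CT(e^{t\Fcal})$ for
\[
\Fcal=t_1+\dots+t_5+\frac1{t_1}+\frac1{t_1t_2}+\frac1{t_1t_2t_3}+\frac1{t_1t_4}+\frac{t_1+t_5}{t_1t_2t_4t_5}.
\]
\end{example}

\begin{example}
In type $G_2$, with $\alpha_1$ long, let $w=s_2s_1s_2$. The threefold $\XX_{w,B}$ is not Gorenstein \cite[\S7]{LRY25}, but Theorem~\ref{mt:mirror} still applies. Its boundary consists of $\XX^{s_1}_{w,B}$, $\XX^{s_2}_{w,B}$ and the Schubert divisors labelled by $\calpha_2$ and $3\calpha_1+2\calpha_2$. The corresponding functions are
\[
t_2,\qquad t_1+t_3,\qquad\frac1{t_1},\qquad\frac{t_1+t_3}{t_1^2t_2^3t_3}.
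\]
For $d=(3k,2k,0,k)$ we obtain $N_X(d)=\binom{3k}{k}$.
\end{example}

\end{document}
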